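\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\nnorm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sg}{sg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

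\title{The Erd\H os Sumset Theorem\\ for Polynomials in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the sumset theorem of Moreira, Richter and Robertson to polynomials of any degree in any number of variables. We give four algebraic conditions under which every set of integers of positive density contains a shift of the values of a finite family of polynomials on increasing tuples from infinite sets. For two variables the conditions are necessary and sufficient. For three variables we exhibit an obstruction that comes neither from congruences nor from growth.
\end{abstract}

\section{Introduction}

Moreira, Richter and Robertson~\cite{MRR} proved that every set $A\subset\N$ of positive density contains a sum $B+C$ of two infinite sets, and Host~\cite{H2} found an ergodic proof. Our purpose is to replace $b+c$ by finite families of polynomials. \emph{Density} always means upper Banach density, that is, the upper limit of $|A\cap I|/|I|$ over intervals $I$ whose lengths tend to infinity.

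Fix $k\geq1$. A \emph{pattern} is a pair $(\psi,w)$, where $\psi\in\Z[x_1,\dots,x_d]$ depends on $x_d$ and $w=w_1\dots w_d$ is a word on the letters $1,\dots,k$. The length $d\geq 1$ may vary with the pattern. A finite family $\Psi$ of patterns is \emph{regular} if for every $A\subset\N$ of positive density there are $t\in\Z$ and disjoint infinite sets $B_1,\dots,B_k\subset\N$ such that
\begin{equation}
\label{eq:regular}
t+\psi(b_1,\dots,b_d)\in A\quad\text{whenever }(\psi,w)\in\Psi,\ \ b_1<\dots<b_d,\ \ b_l\in B_{w_l}\text{ for all }l.
\end{equation}
The theorem of~\cite{MRR} says that $\{(x_1+x_2,12),(x_1+x_2,21)\}$ is regular.

Let $s=(s_1,\dots,s_k)$. The \emph{tails} of a pattern are the polynomials
$$
\psi_l(x_1,\dots,x_l;s)=\psi(x_1,\dots,x_l,s_{w_{l+1}},\dots,s_{w_d}),\qquad 0\leq l\leq d.
$$
Let $b,y_1,y_2,\dots$ be further indeterminates. A \emph{section with letter $j$} is a polynomial of the form $\psi_l(y_{i_1},\dots,y_{i_{l-1}},b;s)$, where $(\psi,w)\in\Psi$, $1\leq l<d$, $w_l=j$ and $i_1<\dots<i_{l-1}$.

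\begin{theorem}
\label{th:main}
A finite family $\Psi$ of patterns is regular if it satisfies the following conditions.
\begin{itemize}
\item[(a)] There are integers $a_1,\dots,a_k\geq1$ such that every pattern has the form $\psi=a_{w_d}x_d+P(x_1,\dots,x_{d-1})$.
\item[(b)] For every pattern and every $l<d$ there are $v\in\Z^k$ and an integer $c\neq0$ such that $\psi_l(x;s+v)=\psi_l(x;s)+c$ identically.
\item[(c)] For every $q\geq1$ there is $s\in\Z^k$ such that the integers $\psi_0(s)$, $(\psi,w)\in\Psi$, are all congruent modulo $q$.
\item[(d)] If $S,S'$ are sections with the same letter, both depending on $b$, and if $\lambda\in\Q$ is such that $S'-\lambda S$ does not depend on $(b,s)$, then $\lambda=1$.
\end{itemize}
\end{theorem}

Here is a concrete case.

\begin{corollary}
\label{cor:main}
Let $A\subset\N$ have positive density and let $k,r\geq1$. Let $\mathcal P$ be a finite set of integer polynomials in $r$ variables, without constant terms, whose terms of degree one have nonnegative coefficients. Then there are $t\in\Z$ and disjoint infinite sets $B_1,\dots,B_k\subset\N$, with union $B$, such that $A-t$ contains all nonempty sums of at most $r$ distinct elements of $B$, and also all the numbers
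$$
b+P(c_1,\dots,c_r)\qquad (P\in\mathcal P,\ 1\le i\le k,\ b\in B_i,\ c_1,\dots,c_r\in B\setminus B_i\text{ smaller than }b).
$$
\end{corollary}

For example, one shift of $A$ contains $B_1+B_2+B_3$ together with all the numbers $x+y^2z^3$, where $x,y,z$ are taken from three different sets and $x$ is the largest. Theorem~\ref{th:main} also allows a nonlinear variable to lie in the same set as the largest one: the pattern $(x_1^2+x_2+x_3,121)$ is regular jointly with the two patterns of~\cite{MRR}.

\begin{theorem}
\label{th:converse}
Every regular family satisfies {\rm(a)} and {\rm(c)}. It satisfies {\rm(b)} for each pattern that has $d\leq2$ or whose last letter is not repeated. In particular, a family of patterns with $d\leq 2$ is regular if and only if it satisfies {\rm(a)}, {\rm(b)} and {\rm(c)}.
\end{theorem}

One could hope that (a), (b) and (c) suffice for every $d$, at least when each set is used only once in each pattern. This is false already for linear forms in three variables:

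\begin{proposition}
\label{prop:counterexample}
The family of the patterns $(x_3-x_2\pm x_1,w)$, where $w$ runs over the permutations of $123$, satisfies {\rm(a)}, {\rm(b)} and {\rm(c)} and is not regular.
\end{proposition}

Thus (d) cannot be omitted from Theorem~\ref{th:main}, nor the sign condition from Corollary~\ref{cor:main}. For $d\geq 3$ we do not determine which of the families violating (b) or (d) are regular.

Kra, Moreira, Richter and Robertson extended~\cite{MRR} to sums of $k$ sets~\cite{K1} and then to sums of at most $r$ elements of one set~\cite{K2}. Corollary~\ref{cor:main} contains both results. It also contains the polynomial Szemer\'edi theorem in $\Z$~\cite{BL}, which we use in the form of~\cite{BLL}. Ordered polynomial sums were proposed in~\cite[Section~3.3]{K3}. For a single set, linear forms were studied by Kousek~\cite{Ko} and Hern\'andez~\cite{He}, and Li and Su~\cite{LS} showed that an ordered sum of two polynomials has to be linear. Ackelsberg~\cite{A} obtained nonlinear patterns in $\Q$. Our theorem does not contain the statement of~\cite{He}, which has no hypothesis like (d), or the results of~\cite{HKR} on unboundedly many summands.

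As in~\cite{H2}, we first make the relevant factor map continuous. The measure $\sigma$ below, and its use in choosing the integers one at a time, are adapted from~\cite{K2,He,HKR}. The van der Corput and Szemer\'edi arguments used there for the inductive step rely on linearity. We replace them by Proposition~\ref{prop:indep} and Lemma~\ref{lem:positive}. The idea of separating nonlinear from linear iterates by entropy comes from Frantzikinakis and Host~\cite{FH}.

The tools are collected in Section~\ref{sec:prelim}. Theorem~\ref{th:main} and its corollary occupy Section~\ref{sec:proof}, and the two negative results occupy Sections~\ref{sec:converse} and~\ref{sec:counterexample}.

\section{Preliminaries}
\label{sec:prelim}

All transformations are invertible and all functions are real valued. Systems need not be ergodic unless this is stated.

\subsection{Averages}

For a bounded function $\phi$ on $\Z^m$ we write $\Av_u\phi(u)=L$ if the averages of $\phi$ along every F\o lner sequence tend to $L$. This quantity is unchanged by automorphisms of $\Z^m$. If it exists, then any iterated limit of averages of $\phi$ over long intervals, when it exists, is equal to it.

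We often use the following \emph{approximation principle}. Let $\mu$ be a probability measure on a compact metric space $X$. Suppose that probability measures $\lambda_n$ on $X^r$ converge weakly* to $\lambda$, and that all their marginals are at most $C\mu$. Then $\int f_1\otimes\dots\otimes f_r\,d\lambda_n\to\int f_1\otimes\dots\otimes f_r\,d\lambda$ for all $f_i\in L^\infty(\mu)$. This follows by approximating the $f_i$ in $L^1(\mu)$ by continuous functions.

\subsection{Nilsystems and seminorms}

We refer to~\cite{HK3} for nilsystems. A nilmanifold $Y=G/\Gamma$ sits on top of a tower
\begin{equation}
\label{eq:tower}
Y=Y_p\to Y_{p-1}\to\dots\to Y_0=\{\text{point}\},
\end{equation}
given by the lower central series of $G$. Here $Y_{i-1}$ is the quotient of $Y_i$ by a compact abelian group $K_i$, whose action commutes with that of $G$.

\begin{theorem}[\cite{L1}]
\label{th:linear}
Let $(Z,T)$ be a nilsystem, $z_0\in Z$, $g_1,\dots,g_r$ continuous functions on $Z$ and $S_1,\dots,S_r$ integer polynomials on $\Z^m$. There are a nilmanifold $Y$, a uniquely ergodic action $\tau$ of $\Z^m$ on $Y$ by translations, a point $y_0\in Y$ and a continuous function $\phi$ such that $\prod_ig_i(T^{S_i(u)}z_0)=\phi(\tau^uy_0)$ for every $u$.
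\end{theorem}

Let $T_1,\dots,T_M$ be commuting transformations preserving a probability measure $\mu$. For $f\in L^\infty(\mu)$, the seminorm $\nnorm f_{T_1,\dots,T_M}$ of~\cite{H1} is the $2^M$-th root of the iterated Ces\`aro limit in $h_1,\dots,h_M$ of
$$
\int\prod_{\ve\in\{0,1\}^M}f\circ T_1^{\ve_1h_1}\cdots T_M^{\ve_Mh_M}\,d\mu .
$$
By~\cite{H1}, it vanishes exactly when $\E(f\mid\CZ_{T_1,\dots,T_M})=0$, for a certain $\sigma$-algebra $\CZ_{T_1,\dots,T_M}$. The seminorm does not depend on the order of the list $T_1,\dots,T_M$ and does not decrease when the list is extended. So the $\sigma$-algebra increases with the list, and it contains the $T_i$-invariant sets for every $i$.

When all the $T_i$ are equal to $T$ these are the seminorms of~\cite{HK1}. We call $f$ \emph{uniform for $T$} if they vanish for every $M$. The following facts are standard; see~\cite{HK3}, and~\cite{CFH} for nonergodic systems. A uniform function remains uniform for $T^c$ with $c\neq0$, for almost every ergodic component, for an absolutely continuous invariant measure, and in any extension. A factor that is also a factor of a $p$-step nilsystem is contained in $\CZ_{T,\dots,T}$, with $T$ repeated $p+1$ times.

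\begin{theorem}[\cite{L2}]
\label{th:char}
Let $p_1,\dots,p_r$ be integer polynomials on $\Z^m$ such that $p_1$ and all the $p_1-p_i$, $i\geq2$, are nonconstant. If $f_1,\dots,f_r\in L^\infty(\mu)$ and $f_1$ is uniform for $T$, then $\Av_u\int\prod_if_i\circ T^{p_i(u)}\,d\mu=0$.
\end{theorem}

This form follows from that of~\cite{L2} by ergodic decomposition, after merging polynomials that differ by constants.

\begin{theorem}[\cite{BLL}]
\label{th:BLL}
If integer polynomials $p_1,\dots,p_r$ on $\Z^m$ have a common root modulo every $q\geq 1$, and if $\mu(E)>0$, then $\Av_u\mu(E\cap T^{-p_1(u)}E\cap\dots\cap T^{-p_r(u)}E)>0$.
\end{theorem}

\subsection{Two facts about entropy}

Let $\Pi$ be the Pinsker $\sigma$-algebra of a system $(X,\mu,T)$. For $f_1,\dots,f_r\in L^\infty(\mu)$ we have
\begin{equation}
\label{eq:pinsker}
\Bigl\|\E\Bigl(\prod_if_i\circ T^{n_i}\Bigm|\Pi\Bigr)-\prod_i\E(f_i\mid\Pi)\circ T^{n_i}\Bigr\|_{L^1(\mu)}\to0\quad\text{as }\min_{i\neq j}|n_i-n_j|\to\infty .
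\end{equation}
Indeed, by~\cite{RS} there is a $\sigma$-algebra $\CA$ such that $T^n\CA$ increases to the full $\sigma$-algebra and $T^{-n}\CA$ decreases to $\Pi$. We can assume that the $f_i$ are measurable for some $T^n\CA$. By reverse martingale convergence, the function with the smallest $n_i$ can be replaced by its conditional expectation on $\Pi$. Then~\eqref{eq:pinsker} follows by induction on $r$.

Now let $\tau$ be a measure preserving action of a group $\Lambda\simeq\Z^m$ on a standard probability space, and let $\CB$ and $\CY$ be invariant $\sigma$-algebras. We say that $\CY$ is \emph{dispersed over $\CB$ along $v\in\Lambda$} if it is generated by an increasing sequence of finite partitions $\alpha$ with the following property: for some $n\geq1$ depending on $\alpha$, the partitions $\tau^{-inv}\alpha$, $i\geq0$, are conditionally independent given $\CB$.

\begin{lemma}
\label{lem:entropy}
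For $1\leq i\leq M$, let $\CY$ be dispersed over $\CB$ along $v_i$, and let $\CD_i$ be an invariant $\sigma$-algebra on which $\tau^{v_i}$ has zero entropy. Then $\CY$ and $\CD_1\vee\dots\vee\CD_M$ are conditionally independent given $\CB$.
\end{lemma}

\begin{proof}
Suppose that $M=1$. Let $\alpha$ and $n$ be as in the definition and let $\beta\subset\CD_1$ be a finite partition. Write $\alpha^J=\bigvee_{0\le i<J}\tau^{-inv_1}\alpha$, and similarly for $\beta$. Then
$$
JH(\alpha\mid\CB)=H(\alpha^J\mid\CB)\leq H(\beta^J)+JH(\alpha\mid\CB\vee\beta).
$$
Since $H(\beta^J)=o(J)$, we get $H(\alpha\mid\CB)=H(\alpha\mid\CB\vee\beta)$, which is the required independence.

Let $M\geq2$. Take bounded functions $G_i$ measurable for $\CD_i$, and a bounded $F$ measurable for $\CY\vee\CB$ with $\E(F\mid\CB)=0$. We must show that $\int FG_1\cdots G_M=0$. It suffices to show that
$$
\bigl\|\E(FG_2\cdots G_M\mid\CB\vee\CD_1)\bigr\|_2^2=\int(F\otimes F)\prod_{i=2}^MG_i\otimes G_i
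$$
vanishes, where the integral is taken in the relatively independent square over $\CB\vee\CD_1$. By the case $M=1$, the two copies of $\CY$ in this square are conditionally independent given $\CB$. Hence $\CY\otimes\CY$ is dispersed over $\CB$ along every $v_i$, and $\E(F\otimes F\mid\CB)=0$. As $\tau^{v_i}$ has zero entropy on $\CD_i\otimes\CD_i$, the integral is $0$ by induction.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}
\label{sec:proof}

We fix a set $A$ of positive density and a family $\Psi$ satisfying (a)--(d). The elements of the sets $B_i$ are chosen one at a time. A measure $\sigma$ keeps track of the constraints that involve elements not yet chosen.

\subsection{Construction of a first system}

For an ergodic system, let $(Z,m_Z,T)$ be the factor generated by all the $\sigma$-algebras $\CZ_{T,\dots,T}$. A bounded function $f$ is uniform if and only if $\E(f\mid Z)=0$. By~\cite{HK1}, $Z$ is an inverse limit of ergodic nilsystems. It is thus distal, uniquely ergodic and of zero entropy.

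There exist a homeomorphism $T$ of a compact metric space $X$, an ergodic measure $\mu$, a point $x_0$ and a clopen set $E$ such that:
\begin{itemize}
\item[(i)] $A=\{n\in\Z\colon T^nx_0\in E\}$ and $\mu(E)>0$.
\item[(ii)] $x_0$ is generic for $\mu$ along a sequence $(\Phi_N)$ of intervals of $\N$ whose lengths tend to infinity.
\item[(iii)] The factor map $\pi\colon X\to Z$ is continuous and commutes with $T$ everywhere.
\end{itemize}
This is the construction of~\cite[Sections 3.1--3.3]{H2}, carried out in $\{0,1\}^\Z$ with $Z$ instead of the Kronecker factor. Its main ingredient, \cite[Proposition~6.1]{HK2}, holds for every distal factor. The intervals can be taken in $\N$: a positive proportion of negative integers would produce an invariant measure, absolutely continuous with respect to $\mu$, that gives no mass to $E$.

We write $z_0=\pi(x_0)$, and $\mu=\int\mu_z\,dm_Z(z)$ for the disintegration of $\mu$ over $Z$.

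\subsection{The measure $\sigma$}

Let $\Omega_m$ be the compact space of families $(z_S)$ of points of $Z$, indexed by the integer polynomials $S$ in $m$ variables, such that $z_{S+1}=Tz_S$. The group $\Z^m$ acts on it by $(\tau^uz)_S=z_{S(\cdot+u)}$. We use the same notation for families of points of $X$. Put $\omega(u)=(T^{S(u)}z_0)_S$. By Theorem~\ref{th:linear}, the weak* limit
$$
\xi_m=\Av_u\delta_{\omega(u)}
$$
exists. It is invariant under $\tau$. We note that
\begin{equation}
\label{eq:marginal}
\begin{gathered}
\text{if $S(\cdot+v)=S+c$ with $c\neq0$, then under any $\tau^v$-invariant}\\
\text{probability measure on $\Omega_m$ the law of $z_S$ is at most $|c|\,m_Z$.}
\end{gathered}
\end{equation}
Indeed, this law is invariant under $T^c$, so the average of $|c|$ consecutive translates of it is $m_Z$.

Let $\CR$ be the set of $R\in\Z[s]$ such that $R(\cdot+v)-R$ is a nonzero constant for some $v\in\Z^k$. We define a random point $(x_R)$ of $X^\CR$ as follows. First choose $(z_R)$ with law $\xi_k$. Then, independently for all $R\in\CR$ without constant term, choose $x_R$ with law $\mu_{z_R}$. Finally put $x_{R+n}=T^nx_R$. This makes sense by~\eqref{eq:marginal}. The law $\sigma$ of this point is invariant under $\tau$, because $T\mu_z=\mu_{Tz}$ almost everywhere.

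A finite set $\CT\subset\CR$ is called \emph{good} if $\sigma(x_R\in E\text{ for all }R\in\CT)>0$. For a polynomial $U$ without constant term and a finite set $\CT$ of polynomials, we write
$$
f^\CT_U=\prod_{n\colon U+n\in\CT}\mathbf 1_E\circ T^n\qquad\text{and}\qquad g^\CT_U=\E(f_U^\CT\mid Z).
$$
These functions are equal to $1$ for all but finitely many $U$. For $\CT\subset\CR$ we have
\begin{equation}
\label{eq:good}
\sigma(x_R\in E\text{ for all }R\in\CT)=\int\prod_Ug_U^\CT(z_U)\,d\xi_k .
\end{equation}

\subsection{Choosing the shift $t$}
\label{subsec:t}

Let $\CT=\{\psi_0\colon(\psi,w)\in\Psi\}$, which is a subset of $\CR$ by (b). We have
\begin{multline*}
\lim_{N\to\infty}\frac1N\sum_{t=1}^N\int\prod_Ug^\CT_U(T^tz_U)\,d\xi_k
=\Av_s\int\prod_Ug_U^\CT(T^{U(s)}z)\,dm_Z(z)\\
=\Av_s\,\mu\Bigl(\bigcap_{R\in\CT}T^{-R(s)}E\Bigr).
\end{multline*}
For continuous functions, the first equality follows by exchanging the averages in $t$ and $s$. It extends to bounded functions by the approximation principle. The second equality follows from Theorem~\ref{th:char}. By (c), Theorem~\ref{th:BLL} applies to the differences between the elements of $\CT$ and a fixed one, so the last average is positive. We can thus fix $t$ such that
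$$
\CT_0=\{t+\psi_0\colon(\psi,w)\in\Psi\}\ \text{ is good.}
$$

\subsection{The joining $\nu$}

Fix an integer $a\geq1$. We consider three kinds of polynomials $S\in\Z[b,s]$.
\begin{itemize}
\item The \emph{old} ones are the elements of $\CR$.
\item The \emph{mixed} ones depend on $b$ and satisfy $S(b,s+v)=S(b,s)+c$ for some $v\in\Z^k$ and some integer $c\neq0$.
\item The \emph{terminal} ones are the polynomials $ab+n$, $n\in\Z$.
\end{itemize}
Let $\CR'$ be the set of all these polynomials. It is stable under translations of $(b,s)$.

For $b\in\N$ let $\nu_b$ be the law of the following random point of $X^{\CR'}$. For old or mixed $S$ its coordinate is $x_{S(b,\cdot)}$, where $(x_R)$ has law $\sigma$. For terminal $S$ its coordinate is $T^{S(b)}x_0$. Let $I_N=\{b\colon ab\in\Phi_N\}$. Passing to a subsequence, we can assume that the weak* limit
$$
\nu=\lim_{N\to\infty}\frac1{|I_N|}\sum_{b\in I_N}\nu_b
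$$
exists. It is invariant under the action $\tau$ of $\Z^{k+1}$. Under $\nu$, the law of each coordinate $x_S$ is at most a constant times $\mu$. For old and mixed $S$ this holds for every $\nu_b$ by~\eqref{eq:marginal}, with a constant independent of $b$. For terminal $S$ it follows from (ii). By (iii), the family $(\pi(x_S))_S$ has the same law under $\nu$ as $(z_S)_{S\in\CR'}$ under $\xi_{k+1}$.

\begin{proposition}
\label{prop:indep}
Let $\CU\subset\CR'$ be a finite set of polynomials without constant terms, in which no two distinct mixed polynomials are proportional. Then for all $f_U\in L^\infty(\mu)$,
\begin{equation}
\label{eq:indep}
\int\prod_{U\in\CU}f_U(x_U)\,d\nu=\int\prod_{U\in\CU}\E(f_U\mid Z)(z_U)\,d\xi_{k+1}.
\end{equation}
\end{proposition}

For the proof we sort the mixed polynomials by the directions in which they are affine. Let
$$
V(S)=\{v\in\Z^{k+1}\colon S(\cdot+v)-S\text{ is constant}\},
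$$
and call this constant $\ell_S(v)$. If $v\in V(S)$, then $S(\cdot+\lambda v)=S+\lambda\ell_S(v)$ for all integers $\lambda$, hence for all rationals $\lambda$. So $V(S)$ is a subgroup with torsion free quotient. The homomorphism $\ell_S$ is nonzero when $S$ is mixed. Translating $S$ changes neither $V(S)$ nor $\ell_S$.

If two translates of $S$ are proportional up to additive constants, then their ratio is $1$, as one sees on the terms of highest degree. Let $U\neq U'$ be mixed elements of $\CU$. It follows that the set of $u$ such that $U(\cdot+u)-U(u)$ is proportional to $U'$ is empty or a coset of $V(U)$. This set does not contain $0$. Since the quotients are torsion free, we can choose a subgroup $\Lambda$ of finite index in $\Z^{k+1}$ that misses all these cosets. For a subgroup $V$ put
$$
\CU_V=\{U(\cdot+u)-U(u)\colon U\in\CU\text{ mixed},\ V(U)=V,\ u\in\Lambda\}.
$$
No two distinct elements of $\CU_V$ are proportional.

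Let $\CB$ be the invariant $\sigma$-algebra generated by the old coordinates, the terminal coordinates, and all the $\pi(x_S)$, $S\in\CR'$.

\begin{lemma}
\label{lem:V}
Under $\nu$ and conditionally on $\CB$, the coordinates $x_S$, $S\in\CU_V$, are independent, with laws $\mu_{\pi(x_S)}$.
\end{lemma}

\begin{proof}
Let $\CW\subset\CU_V$ be finite, let $f_S\in L^\infty(\mu)$ for $S\in\CW$, and suppose that $\E(f_{S_0}\mid Z)=0$ for some $S_0\in\CW$. By multilinearity and density, it suffices to prove that
\begin{equation}
\label{eq:orth}
\int G_1G_2G_3\prod_{S\in\CW}f_S(x_S)\,d\nu=0 .
\end{equation}
Here $G_1$ is a bounded function of the old coordinates and $G_2$ is a bounded function of the terminal ones. The function $G_3$ is a finite product of functions $g(\pi(x_S))$, where each $g$ is a continuous function on one of the nilsystems whose inverse limit is $Z$.

Let $\CW_0$ be the set of $S\in\CW$ such that $\ell_S$ is proportional to $\ell_{S_0}$, and let $F=\prod_{S\in\CW_0}f_S(x_S)$. Choose $v_0\in V\cap(\{0\}\times\Z^k)$ with $\ell_{S_0}(v_0)\neq0$. We make a list $v_1,\dots,v_M$ consisting of the following vectors:
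\begin{itemize}
\item for each $S\in\CW\setminus\CW_0$, a vector $v\in V$ with $\ell_S(v)=0\neq\ell_{S_0}(v)$, which leaves $f_S(x_S)$ invariant;
\item the vector $(1,0,\dots,0)$, which leaves $G_1$ invariant;
\item the vector $v_0$, which leaves $G_2$ invariant, repeated many times.
\end{itemize}
By Theorem~\ref{th:linear}, the factor generated by $G_3$ is a factor of a nilsystem. So if $v_0$ is repeated often enough, all the functions in~\eqref{eq:orth} other than those forming $F$ are measurable for $\CZ_{\tau^{v_1},\dots,\tau^{v_M}}$. It remains to show that
\begin{equation}
\label{eq:box}
\nnorm F_{\tau^{v_1},\dots,\tau^{v_M}}=0 .
\end{equation}
Note that $S_0(\cdot+v_i)\neq S_0$ for every $i$.

For $S\in\CW_0$ and $\ve\in\{0,1\}^M$ consider the polynomial
$$
W(h,b,s)=S\bigl((b,s)+\ve_1h_1v_1+\dots+\ve_Mh_Mv_M\bigr),
$$
and put $f_W=f_S$ and $c_W=\ell_S(v_0)\neq0$. Products over $W$ below run over all pairs $(S,\ve)$. By the approximation principle, the $2^M$-th power of the seminorm in~\eqref{eq:box} is an iterated average, first in $b\in I_N$ and then in $h$, of
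$$
J(h,b)=\int\prod_Wf_W(x_{W(h,b,\cdot)})\,d\sigma .
$$

Put two polynomials $W$ in the same class if their difference does not depend on $s$. The integer $c_W$ depends only on the class $[W]$. We define a random family $(y_{[W]})$ of points of $X$, indexed by the classes. First choose $(\zeta_{[W]})$ with law $\Av_n\delta_{(T^{c_Wn}z_0)_{[W]}}$. Then choose the $y_{[W]}$ independently, with laws $\mu_{\zeta_{[W]}}$. The law $\wh\mu$ of this family is invariant under $\wh T=\prod_{[W]}T^{c_W}$, and its marginals are at most $|c_W|\mu$.

Outside a proper algebraic set of pairs $(h,b)$, polynomials $W(h,b,\cdot)$ from different classes have nonconstant differences. This exceptional set does not affect the iterated average. For the other pairs we claim that
\begin{equation}
\label{eq:J}
J(h,b)=\Av_s\int\prod_Wf_W\bigl(T^{W(h,b,s)}y_{[W]}\bigr)\,d\wh\mu .
\end{equation}
Indeed, put $U_{[W]}(s)=W(h,b,s)-W(h,b,0)$. Let $g_{[W]}$ be the conditional expectation on $Z$ of the product of the functions $f_W\circ T^{W(h,b,0)}$ over the class. The two sides of~\eqref{eq:J} are then
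$$
\int\prod_{[W]}g_{[W]}(z_{U_{[W]}})\,d\xi_k\qquad\text{and}\qquad\Av_s\,\E\prod_{[W]}g_{[W]}\bigl(T^{U_{[W]}(s)}\zeta_{[W]}\bigr).
$$
For continuous $g_{[W]}$ they are equal, as one sees by inserting an average along $v_0$ in the definition of $\xi_k$. The approximation principle gives the general case.

Let $L$ be a positive common multiple of the $c_W$. On a coset $\{u+Ln\}$ of $L\Z^{M+1+k}$ we have $W(u+Ln)=W(u)+c_Wp_W(n)$, where $p_W$ is a nonconstant integer polynomial. The integral in~\eqref{eq:J} becomes
$$
\int\prod_W\wh f_W\circ\wh T^{p_W(n)}\,d\wh\mu,\qquad\text{where }\wh f_W(y)=f_W(T^{W(u)}y_{[W]}).
$$
Let $W_0$ correspond to the pair $(S_0,0)$. The function $\wh f_{W_0}$ is uniform for $\wh T$.

Suppose that $p_W-p_{W_0}$ is constant. Then $W/c_W=W_0/c_{W_0}$, since both sides vanish at $0$. Taking $h=0$ shows that $S$ is proportional to $S_0$, so $S=S_0$. Since no $v_i$ leaves $S_0$ invariant, we also get $\ve=0$. Thus Theorem~\ref{th:char} applies on every coset, and the integral in~\eqref{eq:J} has average $0$ over $(h,b,s)$. This proves~\eqref{eq:box}.
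\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
We modify the functions in four steps, without changing either side of~\eqref{eq:indep}.

\emph{Step 1: the Pinsker factor.} By density we can assume at this step that the terminal function $f_{ab}$, if present, is continuous. Put two nonterminal elements of $\CU$ in the same class if their difference does not depend on $s$. For large $b$, the integral of $\prod f_U(x_U)$ under $\nu_b$ is the terminal factor times an integral under $\xi_k$ of a product over the classes. The function attached to a class is
$$
\E\Bigl(\prod_{U\text{ in the class}}f_U\circ T^{U(b,0)}\Bigm|Z\Bigr).
$$
Within a class, the differences between the integers $U(b,0)$ tend to infinity in absolute value. The factor $Z$ is contained in $\Pi$. By~\eqref{eq:pinsker} and~\eqref{eq:marginal}, we can therefore replace $f_U$ by $\E(f_U\mid\Pi)$ for all nonterminal $U$.

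\emph{Step 2: mixed polynomials.} We replace $f_U$ by $\E(f_U\mid Z)\circ\pi$ for the mixed $U$, treating one group $V(U)$ at a time. Let $V$ be minimal for inclusion among the groups not yet treated. Let $\CY$ be the $\Lambda$-invariant $\sigma$-algebra generated by the $x_S$, $S\in\CU_V$.

Let $v\in\Lambda\setminus V$. For $S,S'\in\CU_V$, there is at most one integer $n$ such that $S(\cdot+nv)-S'$ is constant. So the translates of a finite subset of $\CU_V$ by the multiples of $nv$ are pairwise disjoint modulo constants, provided $n$ is large. By Lemma~\ref{lem:V}, $\CY$ is dispersed over $\CB$ along $v$.

Let $U$ be an untreated mixed polynomial with $V(U)\neq V$. By minimality, and since $\Z^{k+1}/V$ is torsion free, there is $v\in(\Lambda\cap V(U))\setminus V$. Let $\CD_U$ be generated by the $\Pi$-measurable functions of the coordinates $x_{U(\cdot+u)}$, $u\in\Lambda$. On each of these coordinates $\tau^v$ acts as $T^{\ell_U(v)}$, and each has a law absolutely continuous with respect to $\mu$. Hence $\tau^v$ has zero entropy on $\CD_U$. By Step~1, $f_U(x_U)$ is measurable for $\CD_U$.

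The functions attached to old, terminal and already treated polynomials are measurable for $\CB$. By Lemma~\ref{lem:entropy}, the product of the $f_U(x_U)$ over the mixed $U$ with $V(U)=V$ can be replaced by its conditional expectation on $\CB$. By Lemma~\ref{lem:V}, this is the product of the functions $\E(f_U\mid Z)(\pi(x_U))$.

\emph{Step 3: the terminal polynomial.} Let $v=(1,0,\dots,0)$. It acts on $x_{ab}$ as $T^a$. So if $\E(f\mid Z)=0$, then $f(x_{ab})$ is uniform for $\tau^v$. The old coordinates are invariant under $\tau^v$. As in Lemma~\ref{lem:V}, the $\pi(x_S)$ are measurable for the join of the $\sigma$-algebras $\CZ_{\tau^v,\dots,\tau^v}$. Thus $f_{ab}$ can be replaced by $\E(f_{ab}\mid Z)\circ\pi$.

\emph{Step 4: old polynomials.} Under every $\nu_b$, the old coordinates $x_U$, $U\in\CU$, are conditionally independent given $(\pi(x_S))_{S\in\CR'}$, with laws $\mu_{\pi(x_U)}$. Testing against continuous functions of the $\pi(x_S)$ and using the approximation principle, we see that the same holds under $\nu$. This gives~\eqref{eq:indep}.
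\end{proof}

\subsection{Using the nilfactor}

The next lemma deduces positivity on $\Z^{k+1}$ from positivity on a hyperplane.

\begin{lemma}
\label{lem:positive}
Let $S_1,\dots,S_r\in\Z[h,s]$, where $h$ is one variable. Assume that for each $i$ there are $v_i\in\Z^k$ and an integer $c_i\neq0$ with $S_i(h,s+v_i)=S_i(h,s)+c_i$. Let $g_1,\dots,g_r\colon Z\to[0,1]$ be measurable. Then
$$
\delta:=\int\prod_ig_i(z_{S_i(0,\cdot)})\,d\xi_k>0\quad\text{implies}\quad\int\prod_ig_i(z_{S_i})\,d\xi_{k+1}>0 .
$$
\end{lemma}

\begin{proof}
In this proof ``invariant'' refers to the subgroup $\{0\}\times\Z^k$. Choose continuous functions $g_i'\colon Z\to[0,1]$, factoring through a nilsystem, with $\sum_i|c_i|\,\|g_i-g_i'\|_{L^1(m_Z)}<\delta/2$. On $\Omega_{k+1}$ put $G=\prod_ig_i(z_{S_i})$ and $G'=\prod_ig_i'(z_{S_i})$. By~\eqref{eq:marginal},
\begin{equation}
\label{eq:GG}
\int|G-G'|\,d\lambda<\delta/2\quad\text{for every invariant probability measure }\lambda .
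\end{equation}
Moreover, $\int G\,d\lambda$ is a weak* continuous function of such measures $\lambda$, by the approximation principle.

Theorem~\ref{th:linear} gives $Y$, $y_0$ and $\phi$ with $G'(\omega(u))=\phi(\tau^uy_0)$ for $u\in\Z^{k+1}$. Let $\eta$ be a weak* limit point of the averages of $\delta_{\tau^{(0,s)}y_0}$ over large cubes of $\Z^k$. It is invariant and, by~\eqref{eq:marginal} again,
\begin{equation}
\label{eq:phi}
\int\phi\,d\eta=\int\prod_ig_i'(z_{S_i(0,\cdot)})\,d\xi_k>\delta/2 .
\end{equation}

Consider the tower~\eqref{eq:tower}. For a measure $\theta$ on $Y_i$, let $\theta^\sharp$ be its lift to $Y$ by the Haar measures of $K_{i+1},\dots,K_p$. Let $\eta_i$ be the image of $\eta$ on $Y_i$. Then $\eta_0^\sharp$ is the Haar measure of $Y$, $\eta_p^\sharp=\eta$, and
$$
\eta_{i-1}^\sharp=\int_{K_i}(\kappa\eta_i)^\sharp\,d\kappa .
$$

Suppose that $\int G\,d\xi_{k+1}=0$. For $0\leq i\leq p$ we build an invariant probability measure $\lambda_i$ on $\Omega_{k+1}\times Y$ with three properties: its second marginal is $\eta_i^\sharp$, it is carried by the closed set $\{(z,y)\colon G'(z)=\phi(y)\}$, and $\int G\,d\lambda_i=0$.

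For $\lambda_0$ we take a limit point of the averages of $\delta_{(\omega(u),\tau^uy_0)}$ over large cubes of $\Z^{k+1}$. Assume that $\lambda_{i-1}$ is built. For a neighborhood $O$ of the identity in $K_i$, let $\theta_O$ be the average of $(\kappa\eta_i)^\sharp$ over $\kappa\in O$. This measure is invariant and has a bounded density with respect to $\eta_{i-1}^\sharp$. The density is therefore invariant. Multiplying $\lambda_{i-1}$ by it, we get an invariant probability measure with second marginal $\theta_O$ that still has the last two properties. As $O$ shrinks, $\theta_O$ tends to $\eta_i^\sharp$, and any limit point of these measures can serve as $\lambda_i$.

Finally, $\int\phi\,d\eta=\int G'\,d\lambda_p<\delta/2$ by~\eqref{eq:GG}. This contradicts~\eqref{eq:phi}.
\end{proof}

\subsection{Choosing the next integer}

\begin{proposition}
\label{prop:step}
Let $\CT\subset\CR$ be good, let $1\leq j\leq k$ and let $\CS\subset\CR'$ be finite. Assume that
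\begin{itemize}
\item[(1)] $S(s_j,s)\in\CT$ for every $S\in\CS$;
\item[(2)] if $S,S'\in\CS$ are mixed and $S'-\lambda S$ is constant, then $\lambda=1$.
\end{itemize}
Then there are arbitrarily large $b\in\N$ such that $S(b)\in A$ for every terminal $S\in\CS$ and such that $\CT\cup\{S(b,\cdot)\colon S\in\CS\text{ not terminal}\}$ is good.
\end{proposition}

\begin{proof}
We can assume that $\CS\supset\CT$. An integer $b$ has the required properties exactly when $\nu_b(D)>0$, where $D=\{x_S\in E\text{ for all }S\in\CS\}$. Since $D$ is clopen, it suffices to show that $\nu(D)>0$. Let $\CU=\{S-S(0)\colon S\in\CS\}$. By (2) and Proposition~\ref{prop:indep},
$$
\nu(D)=\int\prod_{U\in\CU}g_U^\CS(z_U)\,d\xi_{k+1}=\int\prod_{U\in\CU}g_U^\CS(z_{\wt U})\,d\xi_{k+1},\qquad\text{where }\wt U(h,s)=U(s_j+h,s).
$$
The second equality holds because $(h,s)\mapsto(s_j+h,s)$ is an automorphism of $\Z^{k+1}$.

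We check that each $\wt U$ satisfies the hypothesis of Lemma~\ref{lem:positive}. This is clear if $U$ is old or terminal. Let $U$ be mixed, with $U(b,s+v)=U(b,s)+c$. If $v_j=0$, the same $v$ works for $\wt U$. If $v_j\neq0$, let $R(s)=U(s_j,s)$, which belongs to $\CR$ by (1). We have
$$
\wt U(h,s)=R(s+hv/v_j)-hc/v_j,
$$
so any vector showing that $R\in\CR$ works for $\wt U$.

For $U\in\CU$ and $R=\wt U(0,\cdot)$, hypothesis (1) gives $f_U^\CS\geq f_R^\CT$, hence $g_U^\CS\geq g_R^\CT$. So $\prod_Ug_U^\CS(z_{\wt U(0,\cdot)})$ is positive at almost every point where the integrand of~\eqref{eq:good} is positive. As $\CT$ is good, Lemma~\ref{lem:positive} gives $\nu(D)>0$.
\end{proof}

\subsection{Conclusion}

We build integers $b_1<b_2<\cdots$, and put $b_n$ in the set $B_j$ with $j\equiv n\bmod k$. Given a pattern $(\psi,w)$, call a tuple $x=(b_{i_1},\dots,b_{i_l})$ \emph{admissible} if $i_1<\dots<i_l$ and $b_{i_m}\in B_{w_m}$ for every $m\le l$. Let $\CT_n$ be the set of polynomials $t+\psi_l(x;s)$, where $(\psi,w)\in\Psi$, $0\leq l<d$, and $x$ is admissible with indices at most $n$. By (b) we have $\CT_n\subset\CR$. We require that $\CT_n$ is good and that~\eqref{eq:regular} holds for tuples taken from $b_1,\dots,b_n$. For $n=0$ this was arranged in Section~\ref{subsec:t}.

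We also impose a growth condition. For two sections, consider the matrix with two rows formed by their coefficients at the nonconstant monomials in $(b,s)$. Its $2\times2$ minors are polynomials in the $y_i$. Up to an increasing renaming of the $y_i$, only finitely many polynomials arise in this way. We require that no nonzero minor becomes zero when $b_1,\dots,b_n$ are substituted for $y_1,\dots,y_n$. At each stage this excludes only finitely many values of the next integer.

Suppose that $b_1,\dots,b_n$ are built, and let $j\equiv n+1\bmod k$. Let $\CS$ be the set of polynomials $t+\psi_l(x,b;s)$, where $(\psi,w)\in\Psi$, $1\leq l\leq d$, $w_l=j$, and $x$ is an admissible $(l-1)$-tuple with indices at most $n$. By (a) and (b) we have $\CS\subset\CR'$, with $a=a_j$. The terminal elements are those with $l=d$. Hypothesis (1) of Proposition~\ref{prop:step} holds with $\CT=\CT_n$, because $\psi_l(x,s_j;s)=\psi_{l-1}(x;s)$.

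To check (2), suppose that two mixed elements of $\CS$ have proportional nonconstant parts. Up to the constant $t$, they are obtained from two sections $S,S'$ with letter $j$, both depending on $b$, by substituting $b_i$ for $y_i$. By the growth condition, all the minors of $S,S'$ vanish identically. So $S'-\lambda S$ does not depend on $(b,s)$, for some nonzero rational function $\lambda$ of the $y_i$. With $v$ and $c$ given by (b) for $S$, we get $\lambda c=S'(b,s+v)-S'(b,s)$. Thus $\lambda$ is a polynomial, and by symmetry so is $1/\lambda$. Hence $\lambda\in\Q$, and $\lambda=1$ by (d). The two nonconstant parts are therefore equal.

Proposition~\ref{prop:step} now provides $b_{n+1}>b_n$ with all the required properties. The resulting sets $B_1,\dots,B_k$ satisfy~\eqref{eq:regular}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\Psi$ consist of two types of patterns. The first are the $(x_1+\dots+x_d,w)$ with $d\leq r$ and $w$ arbitrary. The second are the $(x_d+P(x_{i_1},\dots,x_{i_r}),w)$ with $d\leq r+1$, $P\in\mathcal P$, $i_1,\dots,i_r<d$, and $w_d$ different from the other letters of $w$. Condition (a) holds with $a_i=1$, condition (b) with $v$ the basis vector of index $w_d$, and condition (c) with $s=0$.

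For (d), set all the $y_i$ equal to $0$. The terms of degree one of any section then have nonnegative integer coefficients, and one of these is equal to $1$. It is the coefficient of $b$ for the first type, and that of $s_{w_d}$ for the second. So both $\lambda$ and $1/\lambda$ are positive integers, and $\lambda=1$. Theorem~\ref{th:main} applies.
\end{proof}

\section{Proof of Theorem~\ref{th:converse}}
\label{sec:converse}

We use the following form of a construction of Straus (see~\cite[Section~2.1]{K3}).

\begin{lemma}
\label{lem:straus}
Let $W_1,W_2,\ldots\subset\N$ have asymptotic densities $\delta_n$ with $\sum\delta_n<1/2$. Then some set of positive density meets every $W_n$ in a finite set.
\end{lemma}

\begin{proof}
Choose $N_n$ such that $|W_n\cap[N_n,N]|\leq(\delta_n+2^{-n-1})N$ for every $N$, and remove from $\N$ all the sets $W_n\cap[N_n,\infty)$.
\end{proof}

Let $\Psi$ be regular. Take $A=q\N$. Each $B_i$ has an infinite subset lying in one class $s_i$ modulo $q$. Then $t+\psi_0(s)\equiv0\bmod q$ for every pattern, which is (c).

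For (a), note that a polynomial vanishing on all increasing tuples of a product of infinite subsets of $\N$ is zero. Consider the sets $\N\cap(t+\psi(x,\N))$, where $t\in\Z$, $x\in\N^{d-1}$ and $\psi(x,\cdot)$ has degree at least $2$. There are countably many of them, and they have asymptotic density $0$. Apply regularity to the set given by Lemma~\ref{lem:straus}. Then $\psi(x,\cdot)$ has degree at most $1$ for every increasing tuple $x\in B_{w_1}\times\dots\times B_{w_{d-1}}$. Hence $\psi=\gamma(x)x_d+P(x)$, where $\gamma$ is a nonzero polynomial.

Now take $A=\bigcup_n[n!,n!+n]$. Consider two patterns, possibly equal, with the same last letter $i$. Let $x,x'$ be increasing tuples from the corresponding products, with $\gamma(x)\gamma'(x')\neq0$. For all large $b\in B_i$, both $t+\gamma(x)b+P(x)$ and $t+\gamma'(x')b+P'(x')$ belong to $A$. So $\gamma(x)$ and $\gamma'(x')$ are positive. The ratio of the two numbers tends to $\gamma(x)/\gamma'(x')$. They must then eventually lie in the same interval of $A$, and the limit is $1$. Thus $\gamma$ and $\gamma'$ are the same positive constant, which is (a).

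If the last letter of a pattern is not repeated, (b) follows from (a). The remaining case is $d=2$ and $w=ii$. We must show that $R(x)=\psi(x,x)$ has degree exactly $1$. Suppose that it does not. We claim that for every $\ve>0$ there is $q$ such that $R$ takes at most $\ve q$ values modulo $q$. This is clear if $R$ is constant. Otherwise $R(x+1)-R(x)$ is nonconstant. By the Frobenius density theorem, it has a root modulo $p$ for a set of primes with $\sum1/p=\infty$. Modulo each such prime $R$ omits a value, and the claim follows from the Chinese remainder theorem.

We can thus choose moduli $q_t$, $t\in\Z$, such that Lemma~\ref{lem:straus} applies to the sets $W_t=\N\cap(t+R(\Z)+q_t\Z)$. Let $A$ be the set it provides, and suppose that~\eqref{eq:regular} holds. Taking $b_1<b_2$ in an infinite subset of $B_i$ lying in one class modulo $q_t$, we find infinitely many elements of $A\cap W_t$, a contradiction.

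Finally, if all patterns have $d\leq2$ and (a) holds, then every section has the form $a_is_i+P(b)$. So (d) holds, and the last assertion follows from Theorem~\ref{th:main}. \qed

\section{Proof of Proposition~\ref{prop:counterexample}}
\label{sec:counterexample}

Conditions (a), (b) and (c) are immediate. The set $A$ comes from a two point extension of a rotation, on which the symmetry $z\mapsto-z$ lifts to a map of order four.

Let $\alpha$ be an irrational number, let $\T=\mathbb R/\Z$, and let $\Gamma=\{z\in\T\colon 2z\in\Z\alpha\}$. This is a countable subgroup of $\T$. Let $\sg\colon\T\to\{\pm1\}$ be equal to $1$ on $(0,1/2)$ and to $-1$ elsewhere. Define
$$
\rho(z)=\begin{cases}\sg(z)\sg(z+\alpha)&\text{if }\sg(z+\alpha/2)=1,\\ 1&\text{otherwise.}\end{cases}
$$
Let $(\rho_m)_{m\in\Z}$ be the associated cocycle, so that $\rho_1=\rho$ and $\rho_{m+n}(z)=\rho_m(z)\rho_n(z+m\alpha)$. All these functions are continuous at every point outside $\Gamma$.

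For $z\notin\Gamma$, exactly one of the points $z$ and $-z-\alpha$ falls in the first case of the definition. Hence $\rho(z)\rho(-z-\alpha)=\sg(z)\sg(z+\alpha)$. By telescoping, $\rho_m(z)\rho_{-m}(-z)=\sg(z)\sg(z+m\alpha)$ for every $m\in\Z$. Therefore, for $t,m\in\Z$ and $z\notin\Gamma$,
\begin{equation}
\label{eq:mirror}
\rho_{t+m}(z)\,\rho_{t-m}(-z)=\sg(z)\,\phi_t(z+m\alpha),\qquad\text{where }\phi_t(z)=\sg(z)\rho_t(z)\rho_t(-z).
\end{equation}
Outside $\Gamma$ the function $\phi_t$ is continuous and satisfies $\phi_t(-z)=-\phi_t(z)$.

Apply Lemma~\ref{lem:straus} to the sets of $n$ such that $n\alpha$ lies in a small interval around a point of $\Gamma$. We obtain a set $A_0$ of positive density such that the closed set $K$ of limit points of $(n\alpha)_{n\in A_0}$ is disjoint from $\Gamma$. Choose a sign $e$ such that
$$
A=\{n\in A_0\colon\rho_n(0)=e\}
$$
has positive density.

Suppose that $t,B_1,B_2,B_3$ satisfy~\eqref{eq:regular}. Passing to subsets, we can assume that $b\alpha$ tends to a point $z_i$ as $b\to\infty$ in $B_i$. Let $\{i,j,l\}=\{1,2,3\}$ and $u=z_i-z_j$. Take a sequence of pairs $(b,c)\in B_i\times B_j$, with $c\to\infty$ and $b-c\to\infty$, along which $\rho_{b-c}(0)$ has a constant value $e_{ij}$.

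Let $m\in B_l\cup(-B_l)$. Eventually $b-c+t+m\in A$, so $u+(t+m)\alpha\in K$ and $u\notin\Gamma$. Passing to the limit in $e=\rho_{b-c}(0)\,\rho_{t+m}((b-c)\alpha)$ gives $e=e_{ij}\rho_{t+m}(u)$. Exchanging $i$ and $j$ and replacing $m$ by $-m$ gives $e=e_{ji}\rho_{t-m}(-u)$. By~\eqref{eq:mirror}, $\phi_t(u+m\alpha)=e_{ij}e_{ji}\sg(u)$, which does not depend on $m$.

The points $u\pm z_l+t\alpha$ belong to $K$, so $u\pm z_l\notin\Gamma$. Letting $m$ tend to $+\infty$ and to $-\infty$, we obtain
$$
\phi_t(z_i-z_j+z_l)=\phi_t(z_i-z_j-z_l).
$$
Write $p_i=z_i-z_j-z_l$. The last equality reads $\phi_t(-p_j)=\phi_t(p_i)$, that is, $\phi_t(p_i)=-\phi_t(p_j)$. This holds for all $i\neq j$, but three signs cannot be pairwise opposite. \qed

\begin{thebibliography}{99}

\bibitem{A}
Ethan Ackelsberg.
Infinite polynomial patterns in large subsets of the rational numbers.
arXiv:2506.19667.

\bibitem{BL}
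Vitaly Bergelson and Alexander Leibman.
Polynomial extensions of van der Waerden's and Szemer\'edi's theorems.
{\em J. Amer. Math. Soc.}, 9:725--753, 1996.

\bibitem{BLL}
Vitaly Bergelson, Alexander Leibman and Emmanuel Lesigne.
Intersective polynomials and the polynomial Szemer\'edi theorem.
{\em Adv. Math.}, 219:369--388, 2008.

\bibitem{CFH}
Qing Chu, Nikos Frantzikinakis and Bernard Host.
Ergodic averages of commuting transformations with distinct degree polynomial iterates.
{\em Proc. London Math. Soc.}, 102:801--842, 2011.

\bibitem{FH}
Nikos Frantzikinakis and Bernard Host.
Multiple recurrence and convergence without commutativity.
arXiv:2111.01518.

\bibitem{He}
Felipe Hern\'andez.
Infinite linear patterns in sets of positive density.
arXiv:2505.15458.

\bibitem{HKR}
Felipe Hern\'andez, Ioannis Kousek and Trist\'an Radi\'c.
On density analogs of Hindman's finite sums theorem.
arXiv:2510.18788.

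\bibitem{H1}
Bernard Host.
Ergodic seminorms for commuting transformations and applications.
{\em Studia Math.}, 195:31--49, 2009.

\bibitem{H2}
Bernard Host.
A short proof of a conjecture of Erd\H os proved by Moreira, Richter and Robertson.
{\em Discrete Analysis}, 2019:19.

\bibitem{HK1}
Bernard Host and Bryna Kra.
Nonconventional ergodic averages and nilmanifolds.
{\em Ann. of Math. (2)}, 161:397--488, 2005.

\bibitem{HK2}
Bernard Host and Bryna Kra.
Uniformity seminorms on $\ell^\infty$ and applications.
{\em J. Anal. Math.}, 108:219--276, 2009.

\bibitem{HK3}
Bernard Host and Bryna Kra.
{\em Nilpotent Structures in Ergodic Theory.}
American Mathematical Society, Providence, RI, 2018.

\bibitem{Ko}
Ioannis Kousek.
Asymmetric infinite sumsets in large sets of integers.
Preprint, 2025.

\bibitem{K1}
Bryna Kra, Joel Moreira, Florian K. Richter and Donald Robertson.
Infinite sumsets in sets with positive density.
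{\em J. Amer. Math. Soc.}, 37:637--682, 2024.

\bibitem{K2}
Bryna Kra, Joel Moreira, Florian K. Richter and Donald Robertson.
The density finite sums theorem.
arXiv:2504.06424.

\bibitem{K3}
Bryna Kra, Joel Moreira, Florian K. Richter and Donald Robertson.
Problems on infinite sumset configurations in the integers and beyond.
arXiv:2311.06197.

\bibitem{L1}
Alexander Leibman.
Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold.
{\em Ergodic Theory Dynam. Systems}, 25:215--225, 2005.

\bibitem{L2}
Alexander Leibman.
Convergence of multiple ergodic averages along polynomials of several variables.
{\em Israel J. Math.}, 146:303--315, 2005.

\bibitem{LS}
Shisheng Li and Yong Su.
Solutions to several problems on infinite sumset configurations.
arXiv:2610.39637.

\bibitem{MRR}
Joel Moreira, Florian K. Richter and Donald Robertson.
A proof of a sumset conjecture of Erd\H os.
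{\em Ann. of Math. (2)}, 189:605--652, 2019.

\bibitem{RS}
Vladimir A. Rokhlin and Yakov G. Sinai.
Construction and properties of invariant measurable partitions.
{\em Dokl. Akad. Nauk SSSR}, 141:1038--1041, 1961.

\end{thebibliography}

\end{document}
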